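\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\HH}{\mathbf H}
\newcommand{\LL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\rt}{\sqrt{|t|}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Uniqueness of self-shrinkers asymptotic to singular cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that a non-collapsed self-shrinker of bounded geometry, in any dimension and codimension, is determined by its asymptotic cone even when the link is singular, provided the cone is conically stratified. The stratification may have arbitrary depth. We also show that eigenfunctions of the linearized operator have non-zero trace at infinity on such a self-shrinker. As a consequence, we obtain backward uniqueness for closed non-collapsed type I mean curvature flows through non-isolated singularities with stratified final slice.
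\end{abstract}
\maketitle

\section{Introduction}
An $n$-dimensional submanifold $\Sigma\subset\Real^N$ is a \emph{self-shrinker} when
$$
\HH+\frac{x^\perp}{2}=0,
$$
that is, when $\{\sqrt{-t}\,\Sigma\}_{t<0}$ moves by mean curvature. Such flows model singularities. Their limit at $t=0$, the \emph{asymptotic cone} of $\Sigma$, models what the singularity leaves behind. L. Wang discovered that no information is lost in this limit if the cone is \emph{regular}, meaning that its link is smooth.

\begin{thm}[Wang \cite{Wang}; Khan \cite{Khan} in higher codimension]
Two properly embedded self-shrinkers that are smoothly asymptotic to the same regular cone agree outside a compact set.
\end{thm}

Wang's proof builds on the backward uniqueness theorem of Escauriaza, Seregin and \v{S}ver\'ak \cite{ESS}. Bernstein \cite{Bernstein} gave an elliptic proof, by showing that a non-trivial almost eigenfunction of the drift Laplacian has a non-zero trace at infinity. This requires an end on which $\nabla^2|x|^2=2g+O(|x|^{-2})$. On a self-shrinker $\nabla^2|x|^2=2g-4\ip{\HH}{A}$, and the last term need not decay along a singular ray of the cone. It already fails to decay on the product of two non-flat asymptotically conical self-shrinkers. The only earlier result for singular links that we know of is due to Liu \cite{Liu}. It treats the product of a regular cone with $\Real^k$, by working in a wide sector of the regular part. One cannot expect to stay away from the singular rays in general, because backward uniqueness fails in narrow sectors \cite{LS}.

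In this article we treat links with singular strata of any depth. We need two definitions.

\begin{defn}\label{AdmDef}
Let $M=\{M_t\}$ be a smooth mean curvature flow of non-empty, properly embedded $n$-manifolds without boundary in $\Real^N$. Suppose $M$ is either \emph{ancient} ($t<0$) or \emph{closed} ($-1\le t<0$ and $M_t$ compact). We call $M$ \emph{admissible} if there is a $\Lambda$ so that
\begin{enumerate}
\item $M_t$ has an embedded normal tubular neighborhood of radius $\rt/\Lambda$;
\item $\Lambda^{-1}s^n\le |B^{M_t}_s(x)|\le|M_t\cap B_s(x)|\le\Lambda s^n$ for $x\in M_t$ and $s>0$ (only $s\le1$ in the closed case). Here $B^{M_t}_s$ is the intrinsic ball.
\end{enumerate}
The \emph{final slice} $M_0$ is the Hausdorff limit of $M_t$ as $t\to0$. A self-shrinker is admissible if its flow is.
\end{defn}

Thus an admissible self-shrinker is one with bounded extrinsic geometry and uniformly Euclidean volume growth.

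\begin{defn}\label{StratDef}
Let $Y\subset\Real^N$ be a compact set, with $\varrho_*=1$, or a closed cone, with $\varrho_*=\infty$. We call $Y$ \emph{conically stratified} if there are closed sets $\emptyset=X_{-1}\subset X_0\subset\dots\subset X_k=Y$ and constants $\delta\in(0,1]$ and $\Lambda$ so that
\begin{equation}\label{W}
\dist\big(p+\lambda(y-p),Y\big)\le\Lambda\,\frac{|y-p|^{1+\delta}}{\varrho_j(p)^{\delta}},\qquad \varrho_j(p)=\min\{\dist(p,X_{j-1}),\varrho_*\},
\end{equation}
for all $p\in X_j\setminus X_{j-1}$, $y\in Y$ and $\lambda\in[0,2]$.
\end{defn}

In words, $Y$ is close to a cone about $p$ at scales below the distance from $p$ to the deeper strata. No smoothness is assumed. Examples are compact submanifolds, finite polyhedra, their images under $C^{1,\delta}$ diffeomorphisms of $\Real^N$, cones over conically stratified subsets of the sphere, and products of regular cones.

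\begin{thm}\label{MainThm}
Let $\cC\subset\Real^N$ be a conically stratified cone. There is at most one admissible $n$-dimensional self-shrinker with asymptotic cone $\cC$. Moreover, every admissible ancient flow with final slice $\cC$ is the flow of a self-shrinker.
\end{thm}

\begin{cor}\label{ProdCor}
Let $\Sigma$ be an admissible self-shrinker whose cone $\cC$ is conically stratified.
\begin{enumerate}
\item $\Sigma$ is invariant under every orthogonal map and every translation that preserves $\cC$.
\item Suppose $\cC=\cC_1\times\dots\times\cC_m\times\Real^l$, where each $\cC_i$ is the regular cone of a connected, non-compact, embedded asymptotically conical self-shrinker $\Sigma_i$, and $\dim\Sigma=l+\sum\dim\Sigma_i$. Then $\Sigma=\Sigma_1\times\dots\times\Sigma_m\times\Real^l$.
\end{enumerate}
\end{cor}

Theorem \ref{MainThm} is proved together with a linear statement, which carries the non-vanishing of the trace in \cite{Bernstein} over to singular cones. For a normal field $u$ write $\LL u=\Delta u-\frac12\nabla_{x^\top}u$ and $\cA u=\ip{u}{A_{ij}}A_{ij}$. Regular points and traces are defined in Sections \ref{FlowSec} and \ref{JacSec}.

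\begin{thm}\label{TraceThm}
Let $\Sigma$ be an admissible self-shrinker whose cone is conically stratified. If $u\not\equiv0$ is a normal field of polynomial growth with $(\LL+\cA+\lambda)u=0$, then $|x|^{-2\lambda}u$ has a limit at infinity along the regular rays of the cone, and this limit is not identically zero.
\end{thm}

These two theorems have a consequence for flows that are not self-similar.

\begin{thm}\label{ClosedThm}
Let $M$ and $M'$ be admissible closed $n$-dimensional flows. If $M_0=M_0'$ and this set is conically stratified, then $M_t=M_t'$ for all $t\in[-1,0)$. Moreover, the tangent flow at each point of $M_0$ is unique.
\end{thm}

Daniels-Holgate and Hershkovits \cite{DHH} proved backward uniqueness for closed hypersurfaces with isolated asymptotically conical singularities. In Theorem \ref{ClosedThm} the singular set may have positive dimension, and the singularity models may themselves have singular cones.

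\begin{rem}
Non-collapsing cannot be dropped from Theorem \ref{MainThm}. The products of a line with the shrinking $2$-sphere and with Angenent's torus have the same cone. We do not know whether Definition \ref{AdmDef}(1) or the rate in \eqref{W} can be dropped, and we say nothing about neckpinches. Our results do not contain those of \cite{Wang,Khan,Liu}, which apply to ends with boundary, nor that of \cite{DHH}, which needs no rate.
\end{rem}

The proof is an induction on $n$ with three steps.

First, a blow-up argument in the style of Simon \cite{Simon} shows that a field with zero trace decays faster than any power, including along the singular rays. The same argument turns \eqref{W}, a hypothesis on the cone only, into a quantitative description of the self-shrinker near each stratum.

Second, Gaussian frequency functions centered on the strata improve this decay to a stretched exponential. They are of the type used by Agmon--Nirenberg \cite{AN} and Poon \cite{Poon}; see \cite{BL} for mean curvature flow.

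Third, we replace $|x|^2$ by a bounded perturbation that is almost convex on $\Sigma$, and use it in a Carleman estimate. This function is modeled on the convex functions of Graf \cite{Graf} and Yafaev \cite{Yafaev} in $N$-body scattering, with the strata in the role of the collision planes.

The division into a decay estimate and a conditional uniqueness theorem, with Gaussian weights near the singularity, follows \cite{DHH}.

\section{Admissible Flows and Stratified Sets}\label{FlowSec}
In this section we fix notation and describe blow-ups. We write $\nabla$ and $\Delta$ for the induced operators on a submanifold and its normal bundle, and $\bar\nabla$ for the Euclidean derivative. The part of a flow in $\bar B_s(p)\times[-s^2,0)$ is denoted $P_s(p)$.

An admissible flow satisfies $|A|\le C|t|^{-1/2}$. Hence $|\nabla^iA|\le C_i|t|^{-(i+1)/2}$ (for $t\ge-\frac12$ in the closed case), and
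\begin{equation}\label{Haus}
\dist_H(M_t,M_0)\le c_1\rt .
\end{equation}
Consider a sequence of parabolic rescalings of $M$, centered at points of $M_0$ at time $0$, whose time intervals exhaust $(-\infty,0)$. A subsequence converges on $\{t<0\}$, smoothly and with multiplicity one, to an admissible ancient flow. By \eqref{Haus} the final slices converge as well.

Let
$$
\Theta(y,s)=(4\pi s^2)^{-n/2}\int_{M_{-s^2}}e^{-|x-y|^2/4s^2}.
$$
By Huisken's formula \cite{Huisken}, $\Theta(y,s)$ is non-decreasing in $s$, and is constant exactly when $M$ is self-similar about $y$. In particular, limits of rescalings about a fixed point, at small or large scales, are flows of self-shrinkers.

By White's local regularity theorem \cite{White}, there are $\epsilon_0=\epsilon_0(n,N)>0$ and $c=c(n,N,\Lambda)>0$ with the following property. If $y\in M_0$ and $\Theta(y,s)<1+\epsilon_0$, then $P_{cs}(y)$ is a single graph with scale invariant estimates up to $t=0$. Let $\sigma(y)$ be the supremum of all such $s$ (with $s\le\frac12$ in the closed case), or $0$ if there is none. We call $y$ \emph{regular} if $\sigma(y)>0$. Suppose rescalings converge as above, and points $y_i$ of their final slices converge to a regular point $y$ of the limit. Then $\liminf\sigma(y_i)\ge\sigma(y)$, and so the convergence is smooth up to $t=0$ near $y$.

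When $Y$ is a conically stratified cone, \emph{we always assume that the $X_j$ are cones and that $X_0=\{0\}$.} To arrange this, replace $X_j$ by the closure of $\{0\}\cup\bigcup_{a>0}aX_j$ and add $\{0\}$ as a new lowest stratum. This preserves \eqref{W}, which is scale invariant and only becomes weaker when $\varrho_j$ decreases.

Suppose now that $Y=M_0$ is conically stratified and that $M$ is closed or is the flow of a self-shrinker. Put $\Omega=\Real^N$ in the first case and $\Omega=\Real^N\setminus\{0\}$ in the second. A \emph{blow-up} of $M$ is a limit of the parabolic rescalings $s_i^{-1}(M-p_i)$, where $s_i\to0$ and the $p_i\in Y$ lie in a compact subset of $\Omega$.

\begin{lem}\label{ConeLem}
The final slice of a blow-up is a translate of a conically stratified cone. If $M$ is the flow of a self-shrinker, then the blow-up is the product of a line with an admissible ancient flow of dimension $n-1$, whose final slice has the same property.
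\end{lem}
\begin{proof}
Pass to a subsequence along which the sets $s_i^{-1}(X_j-p_i)$ converge locally to closed, possibly empty, sets $X_j^\infty$. These satisfy \eqref{W} with $\varrho_*=\infty$. On the first non-empty $X_j^\infty$ the right side of \eqref{W} vanishes. Hence the final slice $X_k^\infty$ is a cone about any point of that set.

In the self-shrinking case, $M$ and the $X_j$ are invariant under dilation by $1+hs_i/|p_i|$ for each fixed $h$. After rescaling, these dilations converge to translation by $he$, where $e=\lim p_i/|p_i|$. So the blow-up and all the $X_j^\infty$ split off the line $\Real e$. Admissibility and \eqref{W} pass to the other factor.
\end{proof}

\section{Basic Estimates for Jacobi Fields}\label{JacSec}
In this section we define traces and set up the induction. A normal field $U$ along $M$ is a \emph{Jacobi field} if
$$
(\partial_t-\Delta-\cA)U=0,
$$
where $\partial_t$ is the normal connection along normal trajectories. It has \emph{polynomial growth} if $|U|\le C(1+|x|+|t|+|t|^{-1})^K$ for some $K$. Dilation about a point $p$ generates the Jacobi field
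$$
J_p=(x-p)^\perp+2|t|\HH,
$$
which vanishes identically exactly when $M$ is self-similar about $p$.

\begin{lem}\label{BarrierLem}
If $w\ge0$ satisfies $(\partial_t-\Delta)w\le0$ and $w\le(s^2/|t|)^m$ on $P_s(p)$, where $m>0$, then $w\le C(n,m)$ on $P_{s/2}(p)$.
\end{lem}
\begin{proof}
We may take $s=1$. Let $\psi=|t|+c(1-|x-p|^2)^2$. As $(\partial_t-\Delta)|x-p|^2=-2n$, we have $(\partial_t-\Delta)\psi\le-1+4nc$ and $|\nabla\psi|^2\le16c\psi$. Hence $\psi^{-m}$ is a supersolution when $c=c(n,m)$ is small. Since $w\le2^m\psi^{-m}$ on the parabolic boundary, the maximum principle proves the claim.
\end{proof}

We use this together with the elementary implication
\begin{equation}\label{Kato}
|(\partial_t-\Delta)U|\le B\Big(\frac{|U|}{\ell^2}+\frac{|\nabla U|}{\ell}\Big)\quad\Longrightarrow\quad(\partial_t-\Delta)|U|^2\le\frac{2B+B^2}{\ell^2}|U|^2 .
\end{equation}
Near a regular point a Jacobi field satisfies \eqref{Kato} with $\ell$ constant. If it is bounded by a power of $|t|^{-1}$, then Lemma \ref{BarrierLem}, applied to $e^{-Ct}|U|^2$, shows that it is bounded. It therefore extends smoothly to $t=0$ there. The restriction of this extension to the regular points of $M_0$ is the \emph{trace} of $U$.

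\begin{lem}\label{SpecLem}
On the flow of an admissible self-shrinker $\Sigma$, a Jacobi field $U$ of polynomial growth is a finite sum of fields $|t|^\lambda u(x/\rt)$ with $(\LL+\cA+\lambda)u=0$ and distinct $\lambda$. Each summand has polynomial growth, and has zero trace if $U$ does.
\end{lem}
\begin{proof}
Work in $L^2(e^{-|x|^2/4})$. The identity $\LL|x|^2=2n-|x|^2$ gives $\||x|u\|\le C(\|u\|+\|\nabla u\|)$. Hence $\LL+\cA$ is self-adjoint, bounded above and has discrete spectrum. The field $U(e^{-\tau/2}x,-e^{-\tau})$ solves $\partial_\tau u=(\LL+\cA)u$ on $\Sigma$, and its norm grows at most exponentially as $\tau\to-\infty$. So only finitely many eigenvalues occur in it. Each summand is a linear combination of the dilates $U(ax,a^2t)$, which gives the last assertion.
\end{proof}

We will prove the following statements, for all $N$, by induction on $n$.
\begin{enumerate}
\item[$(U_n)$] Two admissible ancient $n$-dimensional flows whose final slices are the same conically stratified cone coincide.
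\item[$(L_n)$] On the flow of an admissible $n$-dimensional self-shrinker with conically stratified cone, a Jacobi field of polynomial growth with zero trace vanishes.
\end{enumerate}
Comparing a flow with its dilates shows that the flows in $(U_n)$ are self-similar when $(U_n)$ holds.

\emph{From here through Section \ref{UCSec}}, $M$ is an admissible $n$-dimensional flow with conically stratified final slice $Y$, and we are in one of two cases:
\begin{enumerate}
\item[(S)] $M$ is the flow of a self-shrinker $\Sigma$, $n\ge1$, and $(U_{n-1})$ and $(L_{n-1})$ hold.
\item[(C)] $M$ is closed, and $(U_n)$ and $(L_n)$ hold.
\end{enumerate}
We let $M'$ be a second admissible flow of the same kind and dimension with final slice $Y$. The symbol $\cK$ denotes an arbitrary compact subset of $\Omega$. Constants may depend on the flows and on $\cK$.

\begin{lem}\label{ModelLem}
Every blow-up of $M$ is a translate of the flow of a self-shrinker. On it, every Jacobi field of polynomial growth with zero trace vanishes. Blow-ups of $M$ and $M'$ along the same sequence coincide.
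\end{lem}
\begin{proof}
In case (C) this follows from Lemma \ref{ConeLem}, $(U_n)$ and $(L_n)$. In case (S) the first and last claims follow from Lemma \ref{ConeLem} and $(U_{n-1})$.

It remains to consider a Jacobi field $U$ of polynomial growth with zero trace on the flow of $\Real\times\tilde\Sigma$. An eigenfunction on $\Real\times\tilde\Sigma$ is a finite sum of products of Hermite polynomials in the first coordinate $z$ with eigenfunctions on $\tilde\Sigma$. By Lemma \ref{SpecLem}, $U$ is therefore a polynomial in $z$. Its leading coefficient is a constant multiple of an iterated difference of $U$ in $z$. So it is a Jacobi field on the flow of $\tilde\Sigma$ with polynomial growth and zero trace, and it vanishes by $(L_{n-1})$. Hence $U=0$.
\end{proof}

Apply Lemma \ref{ModelLem} at scale $\rt$ and use \eqref{Haus}. It follows that, near $\cK$ and for $|t|$ small, $M_t'$ is the normal graph over $M_t$ of a field $U$ with
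\begin{equation}\label{HeightSmall}
|t|^{(i-1)/2}|\nabla^iU|\to0\quad\text{uniformly as }t\to0,\text{ for each }i\ge0 .
\end{equation}
We call $U$ the \emph{height field}. Its trace is zero. Project the equation for $M'$ onto the normal bundle of $M$ along the tangent spaces of $M'$. The result is smooth in $(A,\nabla A,U,\nabla U)$ and affine in $\nabla^2U$, and its linearization is the Jacobi equation. This gives the standard estimate
\begin{equation}\label{HeightEqn}
|(\partial_t-\Delta-\cA)U|\le C\eta\Big(\frac{|U|}{\ell^2}+\frac{|\nabla U|}{\ell}\Big),\qquad\eta=\frac{|U|}{\ell}+|\nabla U|+\ell|\nabla^2U|,
\end{equation}
valid wherever $\ell|A|+\ell^2|\nabla A|\le C$ and $\eta$ is small. One may always take $\ell=\rt$.

Given $\cK$, we fix $s_*\in(0,\frac12)$ so small that, for each $p\in Y\cap\cK$, we have $\bar B_{2s_*}(p)\subset\Omega$ and \eqref{HeightEqn} holds on $P_{s_*}(p)$ with $\ell=\rt$ and $C\eta\le1$.

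\section{Decay at Small Scales}\label{DecaySec}
In this section we show that a field decays, as one zooms in on a point of $Y$, as fast as its trace does. For an exponent $K$ put
$$
\|U\|_{p,s}=\sup_{P_s(p)}\Big(\frac{|t|}{s^2}\Big)^K|U|,\qquad T_{p,s}(U)=\sup_{y}\,\min\Big\{1,\frac{\sigma(y)}{s}\Big\}|U(y,0)|,
$$
where $y$ ranges over the regular points of $Y\cap B_s(p)$.

\begin{prop}\label{DecayProp}
There is a $K_0$ so that for each $K>K_0$ and $\mu>0$ there is a $C$ with the following property. Let $p\in Y\cap\cK$ and $0<s\le s_0\le s_*$. If $U$ is the height field, or a Jacobi field on $P_{s_0}(p)$ with $\|U\|_{p,s_0}<\infty$, then
\begin{equation}\label{DecayEqn}
s^{-\mu}\|U\|_{p,s}\le C\Big(s_0^{-\mu}\|U\|_{p,s_0}+\sup_{s\le r\le s_0}r^{-\mu}T_{p,r}(U)\Big).
\end{equation}
\end{prop}
\begin{proof}
By \eqref{Kato} with $\ell=\rt$, there is a $K_0>0$ so that $|t|^{2K_0}|U|^2$ is a subsolution of the heat equation for all $U$ under consideration.

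Suppose \eqref{DecayEqn} fails with $C=i$ for $U_i$, $p_i$ and $\tilde s_i\le s_{0,i}$. Choose $s_i\in[\tilde s_i,s_{0,i}]$ at which $s^{-\mu}\|U_i\|_{p_i,s}$ is at least half its supremum over that interval. Since $\|U\|_{p,s}\le(s_0/s)^{2K}\|U\|_{p,s_0}$, we have $s_i/s_{0,i}\to0$. Rescale by $s_i$ about $p_i$, and divide $U_i$ by $\|U_i\|_{p_i,s_i}$. This gives fields $V_i$ with $\|V_i\|_{0,1}=1$ such that, for each fixed $s\ge1$,
$$
\|V_i\|_{0,s}\le2s^\mu\ \text{ for large } i,\qquad T_{0,s}(V_i)\to0 .
$$
By parabolic estimates, \eqref{HeightSmall} and \eqref{HeightEqn}, a subsequence converges on $\{t<0\}$ to a Jacobi field $V$ on a blow-up. As $\|V\|_{0,s}\le 2s^\mu$ for $s\ge 1$, it has polynomial growth.

Lemma \ref{BarrierLem} on $P_2(0)$ gives $|V_i|\le C|t|^{-K_0}$ on $P_1(0)$. As $K>K_0$, the supremum defining $\|V_i\|_{0,1}$ is attained at times bounded away from $0$. Hence $V\not\equiv0$.

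Let $y$ be a regular point of the blow-up. Near $y$ the rescalings of $M$ converge smoothly up to $t=0$. By Lemma \ref{ModelLem} the rescalings of $M'$ do too, with the same limit. So on a fixed parabolic neighborhood of $y$ the $V_i$ satisfy the hypothesis of \eqref{Kato} with $B$ and $\ell$ independent of $i$ and $t$. By Lemma \ref{BarrierLem} and parabolic estimates, they are uniformly bounded and uniformly H\"older continuous up to $t=0$ near $y$. Choose points $y_i\to y$ of the rescaled final slices. Then $\sigma(y_i)$ is bounded below, so $V(y,0)=\lim V_i(y_i,0)=0$. Thus $V$ has zero trace, which contradicts Lemma \ref{ModelLem}.
\end{proof}

The first consequence is that $M$ is self-similar about points of the strata, up to errors that decay at a definite rate.

\begin{cor}\label{RateCor}
There are $\gamma\in(0,\frac12)$, $\ell_0$ and $C_i$ with the following property. Let $p\in\cK\cap(X_j\setminus X_{j-1})$, let $\varrho=\min\{\varrho_j(p),s_*\}$, and suppose $\ell=\varrho/\rt\ge\ell_0$. Then
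$$
|\nabla^iJ_p|\le C_i|t|^{(1-i)/2}\ell^{-\gamma}\quad\text{on }M_t\cap B_{2\ell^\gamma\rt}(p).
$$
\end{cor}
\begin{proof}
The trace of $J_p$ at a regular point $y$ is $(y-p)^\perp$. Suppose $0<s=|y-p|\le\varrho$. Put $\sigma'=\min\{\sigma(y),s\}$, $\omega=(s/\varrho)^{\delta/2}$ and $h=c\,\omega\sigma'/s$ with $c$ small. Near $y$, at scale $\sigma'$, the set $Y$ is a graph with curvature at most $C/\sigma'$. Hence \eqref{W} with $\lambda=1+h$ gives
$$
h|(y-p)^\perp|-\frac{Ch^2s^2}{\sigma'}\le\dist\big(y+h(y-p),Y\big)\le\Lambda s\omega^2 .
$$
That is, $(\sigma'/s)|(y-p)^\perp|\le Cs\omega$. Therefore $T_{p,r}(J_p)\le Cr(r/\varrho)^{\delta/2}$ for all $r\le\varrho$. Also $\|J_p\|_{p,\varrho}\le C\varrho$. Proposition \ref{DecayProp}, with $K=K_0+1$, $\mu=1+\frac\delta2$ and $s_0=\varrho$, now gives
$$
\|J_p\|_{p,s}\le Cs(s/\varrho)^{\delta/2}\qquad(s\le\varrho).
$$
Take $s=4\ell^\gamma\rt$, where $\gamma(2K+3)=\frac\delta2$. Then $|J_p|\le C\rt\,\ell^{-\gamma}$ on $B_s(p)$ at times in $[2t,t]$. Interior estimates for the Jacobi equation give the bounds on the derivatives.
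\end{proof}

\begin{cor}\label{InfCor}
Let $U$ be the height field or, in case (S), a Jacobi field of polynomial growth with zero trace. For all $\mu$ and $i$ there is a $C$ so that $|\nabla^iU|\le C|t|^\mu$ on $M_t\cap\cK$ for small $|t|$.
\end{cor}
\begin{proof}
Work on a compact neighborhood of $\cK$ in $\Omega$. For large $K$ the norms $\|U\|_{p,s_*}$ are bounded uniformly in $p$. So Proposition \ref{DecayProp} gives $\|U\|_{p,s}\le C_\mu s^\mu$ for every $\mu$. Together with \eqref{Haus}, this proves the case $i=0$. The other cases follow from interior estimates for a Jacobi field, and by interpolation with \eqref{HeightSmall} for the height field.
\end{proof}

\section{Frequency Bounds near the Strata}\label{FreqSec}
In this section we improve the decay in Corollary \ref{InfCor}.

\begin{thm}\label{ExpThm}
If $U$ is as in Corollary \ref{InfCor}, then there are $\beta>0$ and $C$ so that, for small $|t|$,
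$$
|U|+|\nabla U|\le C\exp(-|t|^{-\beta})\quad\text{on }M_t\cap\cK .
$$
\end{thm}

The main step is a local estimate near a point of a stratum.

\begin{prop}\label{LocalProp}
There are $c,C,\ell_1>0$ so that, for $p$ and $\ell$ as in Corollary \ref{RateCor} with $\ell\ge\ell_1$,
$$
|U|+\rt\,|\nabla U|\le C\exp(-c\ell^\gamma)\quad\text{on }M_t\cap B_{\ell^{\gamma/4}\rt}(p).
$$
\end{prop}
\begin{proof}
All constants below are independent of $p$ unless stated otherwise. Put $\tau=2\log\ell$ and consider the rescaled flow $(M_t-p)/\rt$, parametrized so that it moves normally. Its velocity is $\phi=\HH+\frac12x^\perp=J_p/(2\rt)$. By Corollary \ref{RateCor}, the $C^2$ norm of $\phi$ on $B_{2\ell^\gamma}$ is at most $\epsilon=Ce^{-\gamma\tau/2}$.

Let $u$ be $U$ viewed on the rescaled flow. By Corollary \ref{InfCor} and \eqref{HeightEqn}, $u$ is bounded in $C^2$ on $B_{2\ell^\gamma}$ and
$$
|(\partial_\tau-\LL-\cA)u|\le\epsilon(|u|+|\nabla u|).
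$$
Let $v=\chi(|x|/\ell^\gamma)u$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Norms and inner products below are those of $L^2(e^{-|x|^2/4})$. Fix $c_0\ge1+\sup|\cA|$ and set
$$
S=c_0-\LL-\cA,\qquad I=\|v\|^2,\qquad Q=\ip{Sv}{v}\ge\|v\|^2+\|\nabla v\|^2,\qquad\cN=\frac QI .
$$
The errors due to the cutoff are bounded and supported in $\{|x|\ge\ell^\gamma\}$. So, after increasing the constant in $\epsilon$,
$$
\partial_\tau v=-Sv+c_0v+E,\qquad\|E\|^2\le\epsilon^2Q+b,\qquad b=C\exp(-e^{\gamma\tau}/5).
$$
The $\tau$-derivatives of the metric, the normal connection, $\cA$ and the Gaussian measure are controlled by the $C^2$ norm of $\phi$. Hence
$$
I'=2\ip{v}{\partial_\tau v}+O(\epsilon)I,\qquad Q'=2\ip{Sv}{\partial_\tau v}+O(\epsilon)Q .
$$
For large $\tau$ it follows that
\begin{equation}\label{IEqn}
-3Q-CI-b\le I'\le-Q+CI+b .
\end{equation}
Where $I>0$, the field $w=Sv-\cN v$ is orthogonal to $v$, and so
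\begin{equation}\label{NEqn}
\cN'=\frac{-2\|w\|^2+2\ip{w}{E}}{I}+O(\epsilon)\cN\le C\epsilon\cN+\frac bI .
\end{equation}

We claim that $I(\tau)\le\exp(-e^{\gamma\tau/2})$ for all $\tau$ above a threshold independent of $p$. Suppose this fails at a large $\tau_1$, and put $L=e^{\gamma\tau_1/2}$. By \eqref{IEqn}, $I\ge e^{-L}/C$ on $[\tau_1-1,\tau_1]$. As $I\le C$, integrating the upper bound for $I'/I$ yields a $\tau_2\in[\tau_1-1,\tau_1]$ with $\cN(\tau_2)\le CL$.

Consider the maximal interval beginning at $\tau_2$ on which $b<e^{-\tau}I$. Since $\epsilon$ is integrable, \eqref{NEqn} gives $\cN\le CL$ on this interval. Then \eqref{IEqn} gives
\begin{equation}\label{LowerEqn}
\log I(\tau)\ge-CL(1+\tau-\tau_2).
\end{equation}
If $\tau_1$ is large, then the right side exceeds $\log b+\tau+1$ for every $\tau\ge\tau_2$, because $\log b=C-\frac15L^2e^{\gamma(\tau-\tau_1)}$. So the interval is $[\tau_2,\infty)$ and \eqref{LowerEqn} holds on all of it. But by Corollary \ref{InfCor}, $I$ decays faster than every exponential in $\tau$. This contradiction proves the claim.

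Thus $I\le\exp(-\ell^\gamma)$. The Gaussian weight is at least $\exp(-\ell^{\gamma/2})$ on $B_{2\ell^{\gamma/4}}$. The proposition follows by interpolating between the resulting $L^2$ bound and the $C^2$ bound for $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ExpThm}]
We apply Proposition \ref{LocalProp} on a compact neighborhood of $\cK$ in $\Omega$. Put $d_{-1}=s_*/\rt$ and $d_j=d_{j-1}^{\gamma/8}$ for $0\le j\le k$, and let $|t|$ be small. Given $x\in M_t\cap\cK$, let $j\geq 0$ be the least index with $\dist(x,X_j)\le d_j\rt$. It exists by \eqref{Haus}. Let $p\in X_j$ be nearest to $x$. By minimality, $\dist(p,X_{j-1})\ge\frac12d_{j-1}\rt$. So $\ell\ge\frac12d_{j-1}$ and $|x-p|<\ell^{\gamma/4}\rt$. As $\ell$ is bounded below by a fixed positive power of $|t|^{-1}$, Proposition \ref{LocalProp} gives the estimate at $x$.
\end{proof}

\section{A Weight Adapted to the Strata}\label{WeightSec}
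The Gaussian centered at $p$ is a good weight only where $J_p$ is small. In this section we combine the Gaussians centered on all the strata into a single weight.

\begin{prop}\label{GrafProp}
For each $\epsilon>0$ there is a function $D(x,t)$, smooth in $x\in\Real^N$ and locally Lipschitz in $t<0$, so that on $M_t\cap\cK$, for small $|t|$,
\begin{enumerate}
\item $\bar\nabla^2D\le2|t|^{-1}\mathrm{Id}$;
\item $|4\HH+(\bar\nabla D)^\perp|\le\epsilon|t|^{-1/2}$;
\item $|\bar\nabla^iD|+|t||\partial_t\bar\nabla^iD|\le C_{i,\epsilon}|t|^{-i/2}$ for all $i\ge0$.
\end{enumerate}
In case (S), also $D(x,t)=D(x/\rt,-1)$.
\end{prop}
\begin{proof}
Let $a_k=1$. We will choose $a_{k-1},\dots,a_0$ in turn, each large compared with the preceding one. Set
$$
D^0(x,t)=\min_{0\le j\le k}\ \min_{p\in X_j}\Big(\frac{|x-p|^2}{|t|}-a_j^2\Big).
$$
Let $D(\cdot,t)$ be the convolution of $D^0(\cdot,t)$ with a fixed radial mollifier, scaled to have support in $B_{\rt}$. As $D^0-|x|^2/|t|$ is concave in $x$, (1) holds. In case (S) the $X_j$ are cones, which gives the scaling property.

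Let $x\in M_t\cap\cK$ and $|x'-x|\le2\rt$, and let $(j,p)$ realize the minimum at $x'$. Comparison with the index $k$ and \eqref{Haus} give
$$
|x'-p|\le(a_j+c_1+2)\rt .
$$
Hence $D^0$ and $|t|\partial_tD^0$ are bounded near $x$, and (3) follows.

If $j\geq1$, then comparison with the index $j-1$ gives $\dist(x',X_{j-1})^2\ge(a_{j-1}^2-a_j^2)|t|$. For $a_{j-1}$ large and $|t|$ small, the number $\ell$ of Corollary \ref{RateCor} therefore satisfies $\ell\ge\frac12a_{j-1}$. If $j=0$, then $\ell=s_*/\rt\to\infty$. Since $|x-p|\le(a_j+c_1+4)\rt$, Corollary \ref{RateCor} shows that
$$
|J_p(x,t)|\le\tfrac12\epsilon\rt,
$$
provided each $a_{j-1}$ is large in terms of $a_j$ and $\epsilon$, and $|t|$ is small.

For almost every $x'$ we have $\bar\nabla D^0(x')=2(x'-p(x'))/|t|$, where $p(x')$ is a minimizer. As the mollifier is even, $\bar\nabla D(x)$ is an average of the vectors $2(x-p(x'))/|t|$. So $4\HH+(\bar\nabla D)^\perp$ is an average of the vectors $2J_{p(x')}(x,t)/|t|$. This proves (2).
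\end{proof}

\section{Unique Continuation at Infinity}\label{UCSec}
In this section we are in case (S), and we work on $\Sigma=M_{-1}$.

\begin{thm}\label{UCThm}
Let $u$ be a normal field, defined on $\Sigma$ outside a compact set. Suppose that, for some $\beta>0$ and as $|x|\to\infty$,
$$
|\LL u|\le C|u|+o(1)|\nabla u|\quad\text{and}\quad|u|+|\nabla u|\le C\exp(-|x|^\beta).
$$
Then $u$ vanishes outside a compact set.
\end{thm}

Apply Proposition \ref{GrafProp} with $\cK$ the unit sphere. By scaling, its conclusions hold for $D=D(\cdot,-1)$ on $\Sigma$ outside a compact set. Our substitute for $|x|^2$ is
$$
G=|x|^2-D .
$$
It is convex on $\Real^N$, and $(\bar\nabla G)^\perp=-4\HH-(\bar\nabla D)^\perp$ has length at most $\epsilon$. As $\nabla^2G=\bar\nabla^2G+\ip{A}{\bar\nabla G}$ on $\Sigma$,
\begin{equation}\label{GConvex}
\nabla^2G\ge-C_1\epsilon g,\qquad\text{with }C_1\text{ independent of }\epsilon .
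\end{equation}
Moreover, $x\cdot\bar\nabla D=2\partial_tD$ and $A(x^\top,\cdot)=2\nabla\HH$. So Proposition \ref{GrafProp}(3) shows that
\begin{equation}\label{GBounds}
|\nabla G|^2-4G,\quad\nabla^2G,\quad A(\nabla G,\cdot)\quad\text{are bounded, together with all derivatives.}
\end{equation}
For $\theta\in(0,1)$ and $\alpha\ge1$, define
$$
m(G)=\Big(\frac1{16}+\alpha G^{\theta-1}\Big)^{1/2},\qquad\Psi_\alpha(G)=\frac12\int_1^G\Big(m(s)-\frac14\Big)\,ds .
$$

\begin{prop}\label{CarlemanProp}
For each $\theta\in(0,1)$ there are $\epsilon$, $G_0$ and $C$ so that, for all $\alpha\ge1$ and all smooth normal fields $u$ with compact support in $\{G>G_0\}$,
$$
\int_\Sigma\big(\alpha G^\theta|u|^2+|\nabla u|^2\big)e^{2\Psi_\alpha(G)}\le C\int_\Sigma|\LL u|^2e^{2\Psi_\alpha(G)} .
$$
\end{prop}
\begin{proof}
Norms are now unweighted, and no constant depends on $\alpha$. Put
$$
\Phi=\frac G8+\Psi_\alpha(G),\qquad v=e^{\Phi-|x|^2/8}u,\qquad q=\frac{|\nabla G|^2}{4G},\qquad V=\alpha qG^\theta .
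$$
Then $\nabla\Phi=\frac m2\nabla G$, $m\geq\frac14$ and $|m^{(i)}|\le C_imG^{-i}$. By \eqref{GBounds}, $|q-1|+|\nabla q|\le C/G$ and
$$
|\Delta\Phi|+|\Delta^2\Phi|+|\Delta m|\le Cm .
$$
We have $e^{-|x|^2/8}\LL e^{|x|^2/8}=\Delta-\frac{G}{16}+O(1)$ and $|\nabla\Phi|^2=m^2Gq=\frac G{16}+V+O(1)$. Hence
\begin{equation}\label{ConjEqn}
e^{\Phi-|x|^2/8}\LL u=Sv-Tv+O(1)v,\qquad S=\Delta+V,\qquad T=2\nabla_{\nabla\Phi}+\Delta\Phi .
\end{equation}
Integration by parts gives
$$
-2\ip{Sv}{Tv}=\int4\nabla^2\Phi(\nabla v,\nabla v)+\big(2\nabla\Phi\cdot\nabla V-\Delta^2\Phi\big)|v|^2+O(m)|v||\nabla v| .
$$
The last term comes from the curvature $R^\perp(\nabla\Phi,\cdot)$ of the normal bundle, which is $O(m)$ by the Ricci equation and \eqref{GBounds}.

We estimate the other terms for large $G$. First, $m\nabla_{\nabla G}v=Tv-(\Delta\Phi)v$ and $|m'|\le m/(2G)$. So \eqref{GConvex} gives
\begin{align*}
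4\nabla^2\Phi(\nabla v,\nabla v)&=2m\nabla^2G(\nabla v,\nabla v)+2m'|\nabla_{\nabla G}v|^2\\
&\ge-2C_1\epsilon m|\nabla v|^2-\frac8G|Tv|^2-Cm|v|^2 .
\end{align*}
Second,
$$
2\nabla\Phi\cdot\nabla V=m\alpha G^\theta\big(4\theta q^2+O(G^{-1/2})\big)\ge3\theta mV .
$$
Choose $\epsilon$ so that $(2C_1+1)\epsilon\le\theta/2$, and then choose $G_0$ large. As $V\ge\frac12G_0^\theta$, we obtain
\begin{equation}\label{CommEqn}
\|Sv-Tv\|^2\ge\|Sv\|^2+2\theta\int mV|v|^2-\frac\theta2\int m|\nabla v|^2 .
\end{equation}
On the other hand, $m+C\le V$ when $G_0$ is large, and so
\begin{equation}\label{ShellEqn}
\int m|\nabla v|^2=\int\Big(mV+\frac12\Delta m\Big)|v|^2-\ip{Sv}{mv}\le\|Sv\|^2+2\int mV|v|^2 .
\end{equation}
Together, \eqref{CommEqn} and \eqref{ShellEqn} give
$$
\int V|v|^2+|\nabla v|^2\le C\|Sv-Tv\|^2 .
$$
The term $O(1)v$ in \eqref{ConjEqn} is absorbed by increasing $G_0$. Finally, $v=e^{\Psi_\alpha(G)-D/8}u$, where $D$ and $\nabla D$ are bounded and $|\nabla\Psi_\alpha(G)|^2\le C(m^2-\frac1{16})G\le CV$. This proves the estimate for $u$.
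\end{proof}

\begin{proof}[Proof of Theorem \ref{UCThm}]
Take $\theta<\min\{\beta/2,1\}$. Since $\Psi_\alpha(G)\le\alpha G^\theta/\theta$, the decay of $u$ allows us to apply Proposition \ref{CarlemanProp} to $\chi(G)u$, where $\chi=0$ on $(-\infty,G_1]$ and $\chi=1$ on $[G_1+1,\infty)$. If $G_1>G_0$ is large, then the terms $C|u|+o(1)|\nabla u|$ are absorbed by the left side for all $\alpha\ge1$. As $\Psi_\alpha$ is increasing, this leaves
$$
e^{2\Psi_\alpha(G_1+2)}\int_{\{G\ge G_1+2\}}|u|^2\le Ce^{2\Psi_\alpha(G_1+1)},
$$
with $C$ independent of $\alpha$. But $\Psi_\alpha(G_1+2)-\Psi_\alpha(G_1+1)\to\infty$ as $\alpha\to\infty$. Hence $u=0$ on $\{G\ge G_1+2\}$.
\end{proof}

\section{Self-Shrinkers and Closed Flows}
In this section we close the induction and prove the results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{MainThm} and \ref{TraceThm}]
Theorem \ref{MainThm} follows from $(U_n)$. Theorem \ref{TraceThm} is $(L_n)$ applied to $|t|^\lambda u(x/\rt)$. So it suffices to prove $(U_n)$ and $(L_n)$.

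When $n=0$, an admissible ancient flow is a single static point and its Jacobi fields are constant, so both statements hold. Let $n\ge1$ and assume $(U_{n-1})$ and $(L_{n-1})$. Every admissible $n$-dimensional self-shrinker $\Sigma$ with conically stratified cone then falls under case (S). Note that $\Sigma$ is real analytic and that, by Definition \ref{AdmDef}(2), all its components are unbounded.

To prove $(L_n)$, we may assume by Lemma \ref{SpecLem} that $U=|t|^\lambda u(x/\rt)$ with $(\LL+\cA+\lambda)u=0$. Theorem \ref{ExpThm}, with $\cK$ the unit sphere, shows that $u$ satisfies the hypotheses of Theorem \ref{UCThm}. Hence $u$ vanishes outside a compact set. By analyticity, $u\equiv0$.

Next, let $\Sigma'$ be another admissible self-shrinker with the same cone. The height field has the form $U=\rt\,u(x/\rt)$, where $\Sigma'$ is the graph of $u$ over $\Sigma$ near infinity. By \eqref{HeightSmall} and \eqref{HeightEqn},
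$$
\big|(\LL+\cA+\tfrac12)u\big|\le o(1)(|u|+|\nabla u|).
$$
Theorems \ref{ExpThm} and \ref{UCThm} show that $\Sigma$ and $\Sigma'$ agree outside a compact set. By analyticity, the set of points near which they agree is open and closed in each of them. It meets every component, so $\Sigma=\Sigma'$.

Finally, let $M$ be an admissible ancient flow whose final slice is a conically stratified cone $\cC$. Limits of its rescalings about the origin, at small and at large scales, are flows of admissible self-shrinkers with cone $\cC$. We have just shown that these coincide. So $\Theta(0,s)$ has the same limit at $s=0$ and $s=\infty$, and is therefore constant. Thus $M$ is the flow of a self-shrinker, and $(U_n)$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ProdCor}]
For (1), apply $(U_n)$ to the flow of $\Sigma$ and its image under the given map. For (2), each $\Sigma_i$ is admissible, and hence so is the product. Theorem \ref{MainThm} now applies. Note that the stratification required of $\cC$ always exists here: \eqref{W} holds with $\delta=1$ if $X_j$ is the set of points with at most $j$ non-zero components among the factors $\cC_i$.
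\end{proof}

\begin{proof}[Proof of Theorem \ref{ClosedThm}]
Since $(U_n)$ and $(L_n)$ hold, we are in case (C), and we take $\cK$ to contain the flows. By Corollary \ref{RateCor}, the rescaled flow about any $p\in M_0$ has exponentially decaying speed on each fixed ball. So it converges, and the tangent flow at $p$ is unique.

Let $U$ be the height field, let $\beta$ be as in Theorem \ref{ExpThm}, and let $F=D/4$ with $D$ from Proposition \ref{GrafProp}. Below, $C_2$ denotes constants that are independent of $\epsilon$, and $C$ denotes constants that may depend on it. We work in $L^2(M_t,e^{-F})$ for small $|t|$, and set
$$
S=-\Delta+\nabla_{\nabla F},\qquad I=\|U\|^2,\qquad Q=\ip{SU}{U}=\|\nabla U\|^2 .
$$
Parametrize $M_t$ so that it moves with velocity $\HH-\nabla F$, and denote the corresponding time derivative by a dot. By \eqref{HeightSmall} and \eqref{HeightEqn},
$$
\dot U=-SU+E,\qquad\|E\|^2\le C|t|^{-2}I+\epsilon|t|^{-1}Q .
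$$
The inverse metric evolves by $2(\ip{\HH}{A}+\nabla^2F)$, and Proposition \ref{GrafProp}(1),(2) give
$$
2\big(\ip{\HH}{A}+\nabla^2F\big)=2\bar\nabla^2F+2\ip{\HH+(\bar\nabla F)^\perp}{A}\le\frac{1+C_2\epsilon}{|t|}\,g .
$$
By Proposition \ref{GrafProp}(3), the weighted measure has logarithmic time derivative $\kappa$ with $|\kappa|+\rt\,|\nabla\kappa|\le C/|t|$. The time derivative of the normal connection is $O(|t|^{-3/2})$. Therefore, for almost every $t$,
\begin{align*}
\dot I&=2\ip{U}{\dot U}+\ip{U}{\kappa U},\\
\dot Q&\le2\ip{SU}{\dot U}+\ip{SU}{\kappa U}+\frac{1+C_2\epsilon}{|t|}Q+C|t|^{-3/2}\sqrt{IQ}.
\end{align*}
Here we used $\int\kappa|\nabla U|^2e^{-F}=\ip{SU}{\kappa U}-\ip{\nabla_{\nabla\kappa}U}{U}$.

Where $I>0$, put $\lambda=Q/I$ and $w=SU-\lambda U$. Then $w$ is orthogonal to $U$, and so
\begin{align*}
I\dot\lambda&\le-2\|w\|^2+\ip{w}{2E+\kappa U}+\frac{1+C_2\epsilon}{|t|}Q+C|t|^{-3/2}\sqrt{IQ}\\
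&\le\frac{1+C_2\epsilon}{|t|}Q+\frac{C}{|t|^2}I .
\end{align*}
In terms of $\tau=-\log|t|$ and the frequency $\cN=|t|\lambda$, we have shown that
$$
\frac{d\cN}{d\tau}\le C_2\epsilon\cN+C,\qquad\frac{d}{d\tau}\log I\ge-C(\cN+1).
$$
Fix $\epsilon$ with $C_2\epsilon<\beta$. If $I$ were positive at some time close to $0$, these inequalities would give $I\ge\exp(-C|t|^{-C_2\epsilon})$ at all later times. This contradicts Theorem \ref{ExpThm}. Hence $M_t=M_t'$ for $t$ close to $0$. Two smooth compact mean curvature flows, of any codimension, that agree at one time agree at all earlier times \cite{Zhang}. So $M=M'$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967), 207--229.
\bibitem{BL} J. Baldauf and T.-K. Lee, \emph{Parabolic frequency for the mean curvature flow}, arXiv:2210.14286.
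\bibitem{Bernstein} J. Bernstein, \emph{Asymptotic structure of almost eigenfunctions of drift Laplacians on conical ends}, arXiv:1708.07085.
\bibitem{DHH} J. M. Daniels-Holgate and O. Hershkovits, \emph{Backwards uniqueness for mean curvature flow with asymptotically conical singularities}, arXiv:2507.16805.
\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v{S}ver\'ak, \emph{Backward uniqueness for parabolic equations}, Arch. Ration. Mech. Anal. 169 (2003), 147--157.
\bibitem{Graf} G. M. Graf, \emph{Asymptotic completeness for $N$-body short-range quantum systems: a new proof}, Comm. Math. Phys. 132 (1990), 73--101.
\bibitem{Huisken} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990), 285--299.
\bibitem{Khan} I. Khan, \emph{Uniqueness of asymptotically conical higher codimension self-shrinkers and self-expanders}, arXiv:2005.07611.
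\bibitem{LS} L. Li and V. \v{S}ver\'ak, \emph{Backward uniqueness for the heat equation in cones}, arXiv:1011.2796.
\bibitem{Liu} Y. Liu, \emph{Uniqueness of self-shrinking ends asymptotic to a cylindrical cone}, arXiv:2611.02303.
\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996), 521--539.
\bibitem{Simon} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.
\bibitem{Wang} L. Wang, \emph{Uniqueness of self-similar shrinkers with asymptotically conical ends}, J. Amer. Math. Soc. 27 (2014), 613--638.
\bibitem{White} B. White, \emph{A local regularity theorem for mean curvature flow}, Ann. of Math. (2) 161 (2005), 1487--1519.
\bibitem{Yafaev} D. Yafaev, \emph{Radiation conditions and scattering theory for $N$-particle Hamiltonians}, Comm. Math. Phys. 154 (1993), 523--554.
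\bibitem{Zhang} Z. Zhang, \emph{Note on the backwards uniqueness of mean curvature flow}, arXiv:1709.00798.
\end{thebibliography}
\end{document}
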